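\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{hyp}{Hypothesis Q$(\mu)$}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dd}{\,\mathrm{d}}

\title[Onset of motion in the porous medium equation]{The onset of motion and Bramson's correction\\for the porous medium equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
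We consider the porous medium equation $\partial_t u=\Delta u^m$ when the initial pressure lies below a parabola and matches it to leading order at the edge of the support.
The interface then stands still until an explicit waiting time $T$.
We determine the rate at which it moves off.
In one dimension, the displacement is asymptotic to a multiple of $(t-T)^c|\log(t-T)|^\theta$, where $c$ is the speed of a Fisher--KPP front and $\theta$ is the coefficient of its logarithmic delay.
For smooth convex supports with positive mean curvature, the exponent is $(3m+1)/(m+1)$.
In each case, the rescaled solution converges to a self-similar one.
\end{abstract}
\maketitle

\section{Introduction}

We are concerned with the free boundary in the porous medium equation
\begin{equation}\label{eq:main}
\partial_t u=\Delta u^m,\qquad u(0,\cdot)=u_0\ge0,
\end{equation}
for $(t,x)\in[0,\infty)\times\R^n$ and $m>1$.
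The boundary of the support, or \emph{interface}, is driven by the gradient of the pressure $p\coloneqq\frac{m}{m-1}u^{m-1}$.
If the initial pressure $p_0$ vanishes quadratically, the interface rests for a positive \emph{waiting time}.
In this paper, we find the law by which it then starts to move, in the classical regime where the waiting time is known exactly.

Let $\Omega\subsetneq\R^n$ be open and convex, let $d(x)\coloneqq\operatorname{dist}(x,\Omega^{\mathrm c})$, and suppose
\begin{equation}\label{eq:below}
0\le p_0\le\frac{d^2}{2(m+1)}.
\end{equation}
The constant is only a normalization: any other can be reached by multiplying $u$ by a constant and rescaling time.
The pressure
\begin{equation}\label{eq:parabola}
\frac{(x_n)_+^2}{2(m+1)(1-t)}
\end{equation}
defines a solution of \eqref{eq:main}, so by comparison $u$ is supported in $\overline\Omega$ until time $1$.
In one dimension, Aronson, Caffarelli, and Kamin~\cite{ACK} showed that if \eqref{eq:below} is an equality to leading order at the edge, then the waiting time is exactly $1$.
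Under a further monotonicity assumption on the data, they also showed that the interface leaves with zero speed.

These results do not give the rate of departure, and neither does scaling, because \eqref{eq:parabola} is invariant under independent dilations of space and time.
Indeed, Lacey, Ockendon, and Tayler~\cite{LOT} constructed self-similar waiting-time solutions with a continuum of exponents.
The problem is to decide which of them, if any, a given initial condition selects.
The start of the motion has been studied formally and numerically~\cite{KC,Lacey,GV}, but to our knowledge this selection problem has not been resolved rigorously.

The answer depends on how quickly $p_0$ approaches the parabola.
Define
\[
\kappa\coloneqq\sqrt{\frac{2(m+1)}{m-1}}>\sqrt2
\qquad\text{and}\qquad
\mathsf c(\nu)\coloneqq\frac{(1+\nu)(1+\kappa^{-2}\nu)}{\nu}.
\]
The function $\mathsf c$ is strictly decreasing on $(0,\kappa]$, and its minimum over $\nu>0$ is $c_*\coloneqq\mathsf c(\kappa)=(1+\kappa^{-1})^2$.
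Given $\mu>0$, we consider the following data.

\begin{hyp}
The function $u_0$ is bounded and continuous and satisfies \eqref{eq:below}.
Moreover, one of the following holds for some $b\ge0$.
\begin{enumerate}
\item[(a)] We have $n=1$, $\Omega=(0,\infty)$, and, for some $\eps_0>0$,
\[
p_0(x)=\frac{x^2}{2(m+1)}\big[1-bx^\mu+O(x^{\mu+\eps_0})\big]\quad\text{as }x\searrow0.
\]
If $\mu\le\kappa$, then $b>0$.
\item[(b)] We have $n\ge2$ and $\mu=1$.
The convex set $\Omega$ is bounded and smooth with positive mean curvature, and $0\in\partial\Omega$ has inner normal $e_n$.
The function $u_0$ is H\"older continuous, and
\[
p_0(x)=\frac{d(x)^2}{2(m+1)}\big[1-b\,d(x)+O(|x|^2)\big]\quad\text{as }x\to0.
\]
\end{enumerate}
\end{hyp}

The expansion in (b) follows from \eqref{eq:below} whenever $2(m+1)p_0/d^2$ is $C^2$ up to the boundary near $0$ and equals $1$ there.
We measure the displacement of the interface by
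\[
\zeta(t)\coloneqq\sup\big(\{0\}\cup\{r>0 : u(t,-re_n)>0\}\big).
\]
Its size is given by $\ell(\lambda)\coloneqq\lambda^c|\log\lambda|^\theta$, where
\[
(c,\theta)\coloneqq
\begin{cases}
(\mathsf c(\mu),0)&\text{if }\mu<\kappa,\\
(c_*,\tfrac1{2\kappa})&\text{if }\mu=\kappa,\\
(c_*,\tfrac3{2\kappa})&\text{if }\mu>\kappa.
\end{cases}
\]

\begin{theorem}\label{thm:line}
Suppose $u_0$ satisfies case \textup{(a)} of Hypothesis \textup{Q}$(\mu)$.
Then there exists $C\in(0,\infty)$ such that
\[
\zeta(t)\sim C\,(t-1)^c\,|\log(t-1)|^\theta\quad\text{as }t\searrow1.
\]
If $\mu\le\kappa$, then $C=\eta(m,\mu)\,b^{-1/\mu}$, where $\eta(m,\mu)$ depends only on $m$ and $\mu$.
\end{theorem}

\begin{remark}
All three regimes occur for Aronson's example~\cite{A70}, in which $2(m+1)p_0=\sin^2x$ on $[0,\pi]$ and $\mu=2$.
The displacement is of order $(t-1)^{3m/(m+1)}$ when $m<3$, of order $(t-1)^{9/4}|\log(t-1)|^{1/4}$ when $m=3$, and of order $(t-1)^{c_*}|\log(t-1)|^{3/(2\kappa)}$ when $m>3$.
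\end{remark}

In higher dimensions, curvature acts like a cubic term in the pressure.
Let $H$ denote the sum of the principal curvatures of $\partial\Omega$ at $0$.

\begin{theorem}\label{thm:convex}
Suppose $u_0$ satisfies case \textup{(b)} of Hypothesis \textup{Q}$(1)$.
Then
\[
\zeta(t)\sim\frac{\eta(m,1)}{b+\frac{m-1}{3m+1}H}\,(t-1)^{\frac{3m+1}{m+1}}\quad\text{as }t\searrow1.
\]
\end{theorem}

The third regime of Theorem~\ref{thm:line} is the fastest start that \eqref{eq:below} allows.

\begin{corollary}\label{cor:universal}
There exist $C,\lambda_0>0$ depending only on $m$ with the following property.
Let $\Omega\subsetneq\R^n$ be open and convex, and let $u_0$ be any bounded continuous function satisfying \eqref{eq:below}.
Then for $0<\lambda<\lambda_0$, the support of $u(1+\lambda,\cdot)$ lies within distance
\[
C\,(\sup p_0)^{1/2}\,\lambda^{c_*}|\log\lambda|^{3/(2\kappa)}
\]
of $\Omega$.
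\end{corollary}

\noindent
Since $c_*>1$, the interface has zero speed at time $1$, with no regularity or monotonicity assumption on the data beyond continuity.

We deduce these results from a description of the whole solution near $(1,0)$.

\begin{theorem}\label{thm:profile}
Under Hypothesis \textup{Q}$(\mu)$, the solutions
\begin{equation}\label{eq:blowup}
u_\lambda(t,x)\coloneqq\big(\lambda/\ell(\lambda)^2\big)^{\frac1{m-1}}\,u\big(1+\lambda t,\ell(\lambda)x\big)
\end{equation}
converge locally uniformly on $\R\times\R^n$ as $\lambda\searrow0$.
The limit is a nonzero solution $\cU(t,x_n)$ that satisfies
\begin{equation}\label{eq:selfsim}
\cU(St,S^cx_n)=S^{\frac{2c-1}{m-1}}\,\cU(t,x_n)\quad\text{for all }S>0.
\end{equation}
Up to the dilations $\cU\mapsto L^{-2/(m-1)}\cU(t,Lx_n)$, it depends only on $m$ and $c$.
\end{theorem}

The regime \eqref{eq:below} should be distinguished from the one in which a wave from the interior overruns a flatter edge.
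There the interface has a corner, as Aronson, Caffarelli, and V\'azquez showed~\cite{ACV}; see also~\cite{V84} for general bounds on the waiting time.
We do not treat data that cross above the parabola.
Once the interface is moving, it is much better understood.
It is $C^1$~\cite{CF} and in fact analytic~\cite{Ang} in one dimension, and Liu, Wang, and Zhou~\cite{LWZ} have recently shown that it is smooth outside a convex initial support in every dimension.

\subsection*{Connection with the Fisher--KPP equation}
Although \eqref{eq:main} has no reaction term, it contains a pulled front.
Take $n=1$ and let $s=-\log x$ and $\tau=-\log(1-t)$.
A logarithmic coordinate removes the degeneracy at a quadratic zero; Dunlap and Graham~\cite{DG} use this device for the related equation $\partial_tu=\frac12u\partial_x^2u$.
We apply it to the potential $w$ with $\partial_x^2w=u$, which solves the dual equation $\partial_tw=(\partial_x^2w)^m$ (see, e.g.,~\cite{BHV}).
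Let $\phi$ be the relative amount by which $w$ falls short of the potential of \eqref{eq:parabola}.
We will see that
\begin{equation}\label{eq:KPP}
\partial_\tau\phi=\kappa^{-2}\partial_s^2\phi-(1+\kappa^{-2})\partial_s\phi+\phi-\tfrac1{m-1}N,\qquad0\le N\le C\phi^{4/3},
\end{equation}
for $\tau\ge1$.
The sign of $N$ comes from the convexity of the dual equation.

Thus the explicit solution $\phi=0$ is unstable, and is invaded by a front that reaches $x=0$ at time $1$.
Its position $s\approx c\tau-\theta\log\tau$ corresponds to $x\approx\ell(1-t)$.
The tail $\e^{-\nu s}$ travels at speed $\mathsf c(\nu)$, and the three values of $\theta$ are those found by Bramson~\cite{B83} for the Fisher--KPP equation.

We cannot quote Bramson's theorem, because $N$ depends on $\partial_s^2\phi$ and the equation degenerates behind the front.
Ahead of the front, we follow Hamel, Nolen, Roquejoffre, and Ryzhik~\cite{HNRR,NRR} in comparing with a Dirichlet heat equation and matching at an intermediate distance.
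We then identify the limit through a uniqueness theorem for ancient solutions.
The logarithm found here is unrelated to that in~\cite{DQZ}, which concerns \eqref{eq:main} with an added reaction.

\subsection*{Organization}
Section~\ref{sec:deficit} derives \eqref{eq:KPP} and its analog on curved domains.
In Section~\ref{sec:edge}, we find the asymptotics of $\phi$ ahead of the front.
Section~\ref{sec:limits} identifies the limit of $u_\lambda$ for $t<0$.
We pass through the waiting time and prove the main results in Section~\ref{sec:onset}.

\section{The deficit and its potential}\label{sec:deficit}

In this section, we rewrite \eqref{eq:main} as a linear equation with a signed, superlinear error.
We assume Hypothesis Q$(\mu)$ from now on.

\subsection*{Notation}
The constants implicit in $\lesssim$ and $O(\cdot)$ may depend on $m$, $\Omega$, and $u_0$.
We write $x=(x',x_n)$; when $n=1$, all terms involving $x'$ are absent.
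Let $a\coloneqq\kappa^{-2}$ and $q\coloneqq2/(m-1)$.
We fix $\mu'\in(\mu,\frac43\mu]$ such that $\mu'\le\mu+\eps_0$ in case (a), and such that $\mu'<\kappa$ if $\mu<\kappa$.

\subsection{Standard facts}
By a solution, we mean a nonnegative continuous distributional solution.
We use the following properties; see~\cite{V07} for a general account.
\begin{enumerate}
\item[(F1)] Solutions on a strip $[t_0,t_1]\times\R^n$ are ordered if they are ordered at time $t_0$~\cite{BCP,DK}.
The same holds on a bounded cylinder if they are ordered on its parabolic boundary.
\item[(F2)] Bounded solutions satisfy interior H\"older estimates that depend only on the bound, $m$, and $n$~\cite{DF}.
Where they are also bounded below by a positive constant, all their derivatives satisfy interior estimates.
\item[(F3)] A solution that is positive at a point remains positive there.
A nonzero solution that exists for all later times eventually becomes positive at every point.
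Both claims follow from comparison with Barenblatt solutions.
\end{enumerate}

\subsection{Change of variables}
For $t<1$, define
\begin{equation}\label{eq:UW}
U\coloneqq\left[\frac{(m-1)d^2}{2m(m+1)(1-t)}\right]^{\frac1{m-1}}
\qquad\text{and}\qquad
W\coloneqq\frac{d^2U}{(q+1)(q+2)}.
\end{equation}
Then
\begin{equation}\label{eq:Wt}
\partial_tW=U^m=\frac{W}{(m-1)(1-t)}.
\end{equation}
Comparing $u$ with the solution \eqref{eq:parabola} in each supporting half-space of $\Omega$, we find $u\le U$.
We define the potential
\[
w(t,x)\coloneqq w_0(x)+\int_0^tu^m(t',x)\dd t',
\]
where $w_0(x)\coloneqq\int_0^x(x-y)u_0(y)\dd y$ in case (a) and $w_0\coloneqq W(0,\cdot)$ in case (b).
Then $0\le w\le W$ and
\begin{equation}\label{eq:Lapw}
\Delta w=u-u_0+\Delta w_0.
\end{equation}
Let $\tau\coloneqq-\log(1-t)$, and define the \emph{deficits} $\psi(\tau,x)$ and $\phi(\tau,x)$ for $x\in\Omega$ by
\[
u=U(1-\psi)\qquad\text{and}\qquad w=W(1-\phi).
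\]
Both take values in $[0,1]$.
By \eqref{eq:Wt},
\begin{equation}\label{eq:ODE}
(m-1)\partial_\tau\phi=f(\psi)-\phi,\qquad f(\psi)\coloneqq1-(1-\psi)^m.
\end{equation}
The function $f$ is increasing and strictly concave, and $f(\psi)\ge\psi$.
In particular,
\begin{equation}\label{eq:average}
\phi(\tau,x)\gtrsim\int_{\tau-1}^\tau\psi(\tau',x)\dd\tau'\quad\text{for }\tau\ge1.
\end{equation}

Now fix $d_0>0$ such that $d$ is smooth on the collar $\{0<d<2d_0\}$.
In case (a), we also require that $u_0>0$ there.
By \eqref{eq:Lapw}, and Schauder estimates when $n\ge2$, the function $\phi$ is $C^1$ in $\tau$ and $C^2$ in $x$ on the collar for $\tau>0$.
Let $h\coloneqq-d\,\Delta d/(q+1)$.
Then $0\le h\lesssim d$ by convexity, and $h=0$ in case (a).
Define
\[
\cA v\coloneqq U^{-1}\Delta(Wv)=\frac{d^2\Delta v+2(q+2)\,d\,\nabla d\cdot\nabla v}{(q+1)(q+2)}+(1-h)v.
\]
A direct computation gives
\begin{equation}\label{eq:powers}
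\cA d^\nu=\Big[\Lambda(\nu)-\frac{q+2+\nu}{q+2}\,h\Big]d^\nu
\qquad\text{and}\qquad
\cA|x'|^2\le|x'|^2+O(d|x'|+d^2),
\end{equation}
where $\Lambda(\nu)\coloneqq\frac{(q+1+\nu)(q+2+\nu)}{(q+1)(q+2)}$ satisfies
\begin{equation}\label{eq:dispersion}
m\Lambda(\nu)-1=(m-1)(1+\nu)(1+a\nu).
\end{equation}
Dividing \eqref{eq:Lapw} by $U$, we obtain $\psi=\cA\phi+\sigma$, where $\sigma=0$ in case (a) and
\begin{equation}\label{eq:sigma}
\sigma=\e^{-\frac\tau{m-1}}\psi(0,\cdot)+\big(1-\e^{-\frac\tau{m-1}}\big)h
\end{equation}
in case (b).
So \eqref{eq:ODE} becomes
\begin{equation}\label{eq:linear}
\cL\phi\coloneqq(m-1)\partial_\tau\phi-m\cA\phi+\phi=m\sigma-N,
\end{equation}
where $N\coloneqq m\psi-f(\psi)$ satisfies $0\le N\lesssim\psi^2$.
In case (a), this holds on all of $\Omega$.

We often work in $\cO\coloneqq\Omega\cap B_{r_0}(0)$, with $r_0<d_0$ so small that $u_0>0$ and $|x|^2\lesssim d^2+|x'|^2$ in $\cO$.
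There, Hypothesis Q$(\mu)$ yields
\begin{equation}\label{eq:psi0}
\psi(0,\cdot)=\tfrac{b}{m-1}d^\mu+O(d^{\mu'}+|x'|^2).
\end{equation}
The maximum principle in $\cO$ requires no condition on $\partial\Omega$.
Precisely, suppose $\partial_\tau v\le\gamma_1\cA v+\gamma_2v$ with bounded coefficients $\gamma_1\ge0$ and $\gamma_2$, and $v$ is bounded on bounded time intervals.
If $v\le0$ at $\tau=0$ and on $\Omega\cap\partial B_{r_0}$, then $v\le0$.
To see this, subtract $\eps\e^{K\tau}d^{-1}$, which by \eqref{eq:powers} is a supersolution for large $K$, and let $\eps\searrow0$.

\subsection{The nonlinear term}
Although $\psi$ involves two derivatives of $\phi$, it is controlled by the value of $\phi$ at the same point.

\begin{lemma}\label{lem:pointwise}
For $\tau\ge1$ and $x\in\Omega$, we have $\psi^{3/2}\lesssim\phi$, and hence $N\lesssim\phi^{4/3}$.
\end{lemma}
\begin{proof}
Fix $x_0\in\Omega$ and $\tau_0\ge1$, and let $t_0=1-\e^{-\tau_0}$.
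The function
\[
\hat u(t,x)\coloneqq u\big(t_0+(1-t_0)t,\,x_0+d(x_0)x\big)/U(t_0,x_0)
\]
solves $\partial_t\hat u=\frac{m-1}{2m(m+1)}\Delta\hat u^m$.
Because $u\le U$, it is bounded on $(-1,\frac12)\times B_1$ by a constant depending only on $m$.
By (F2), it is uniformly H\"older near $(0,0)$.
The same is therefore true of $\Psi\coloneqq\psi(\cdot,x_0)$ near $\tau_0$.
Let $\Psi_0\coloneqq\Psi(\tau_0)$.
If $\Psi_0\ge\frac12$, then \eqref{eq:average} gives $\phi(\tau_0,x_0)\gtrsim1$.

Suppose instead that $0<\Psi_0<\frac12$.
Then $\hat u\ge\frac14$ on a neighborhood of $(0,0)$ of fixed size, so $|\Psi''|\lesssim1$ on $[\tau_0-\eps,\tau_0+\eps]$ for a fixed $\eps>0$.
Expanding the nonnegative quantities $\Psi(\tau_0\pm\eps\sqrt{\Psi_0})$ about $\tau_0$, we obtain Glaeser's inequality $|\Psi'(\tau_0)|\lesssim\sqrt{\Psi_0}$~\cite{G}.
Thus $\Psi\ge\Psi_0/2$ on an interval ending at $\tau_0$ of length $\gtrsim\sqrt{\Psi_0}$.
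The lemma follows from \eqref{eq:average}.
\end{proof}

For small times, we use a barrier instead.

\begin{lemma}\label{lem:short}
For $\tau\le1$ and $x\in\cO$, we have $\psi\lesssim d^\mu+|x'|^2$.
\end{lemma}
\begin{proof}
By (F2) and (F3), $u$ is positive and smooth in $\cO$ for $t>0$.
Let $\chi\coloneqq f(\psi)$, so that $u^m=U^m(1-\chi)$.
Then \eqref{eq:main} and \eqref{eq:Wt} give $(m-1)\partial_\tau\psi=\cA\chi+h-\psi$.
Hence
\[
(m-1)\partial_\tau\chi\le f'(\psi)(\cA\chi+h),\qquad0\le f'\le m.
\]
The function $\rho\coloneqq d^\mu+|x'|^2$ satisfies $\cA\rho\lesssim\rho$ and $h\lesssim\rho$.
So $K\e^{K\tau}\rho$ is a supersolution when $K$ is large.
By \eqref{eq:psi0}, it also dominates $\chi$ at $\tau=0$ and on $\Omega\cap\partial B_{r_0}$.
Therefore $\psi\le\chi\le K\e^{K\tau}\rho$.
\end{proof}

\section{The leading edge}\label{sec:edge}

We now determine $\phi$ just ahead of the front.
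Define
\[
\xi(\tau,x)\coloneqq\log\frac{\ell(\e^{-\tau})}{d(x)}=-\log d(x)-c\tau+\theta\log\tau,
\]
and let $g(\xi)\coloneqq\e^{-\mu\xi}$ if $\mu<\kappa$ and $g(\xi)\coloneqq\xi\e^{-\kappa\xi}$ if $\mu\ge\kappa$.

\begin{proposition}\label{prop:edge}
There exist $Z,C\in(0,\infty)$ with the following property.
Suppose $\tau_j\to\infty$, $x_j\to0$ in $\Omega$, $\e^{\tau_j}|x_j'|\to0$, and $\xi(\tau_j,x_j)\to\xi_\infty\in[1,\infty)$.
Then
\[
\limsup_{j\to\infty}\left|\frac{\phi(\tau_j,x_j)}{Zg(\xi_\infty)}-1\right|\le\frac{C}{\xi_\infty}.
\]
If $\mu<\kappa$, then, with $H\coloneqq0$ in case \textup{(a)},
\begin{equation}\label{eq:Z}
Z=\frac{1}{(m-1)\Lambda(\mu)}\Big(b+\frac{m-1}{3m+1}H\Big).
\end{equation}
If $\mu=\kappa$, then $Z$ is the right side of \eqref{eq:Z} divided by $\sqrt{\pi a}$.
\end{proposition}

In both parts of the proof, we use the initial value
\begin{equation}\label{eq:phi0}
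\phi(0,\cdot)=A_0d^\mu+O(d^{\mu'})\quad\text{in }\cO.
\end{equation}
In case (a), we have $A_0=\frac{b}{(m-1)\Lambda(\mu)}$, as we see by integrating $U\psi$ twice and using \eqref{eq:psi0}.
In case (b), $\phi(0,\cdot)=0$ and $A_0=0$.

\subsection{Slow decay}
When $\mu<\kappa$, the front is carried by a single mode of $\cL$.

\begin{proof}[Proof of Proposition~\ref{prop:edge} when $\mu<\kappa$]
By \eqref{eq:sigma} and \eqref{eq:psi0}, and because $\Delta d=-H+O(|x|)$, we have $\sigma=\sigma_1(\tau)d^\mu+O(d^{\mu'}+|x'|^2)$ in $\cO$.
Here $\sigma_1=0$ in case (a), while in case (b),
\[
\sigma_1(\tau)=\e^{-\frac\tau{m-1}}\frac{b}{m-1}+\big(1-\e^{-\frac\tau{m-1}}\big)\frac{H}{q+1}.
\]
Let $A$ solve $A'=\mu cA+\frac m{m-1}\sigma_1$ with $A(0)=A_0$.
Then
\[
\e^{-\mu c\tau}A(\tau)\to Z\coloneqq A_0+\frac m{m-1}\int_0^\infty\e^{-\mu c\tau}\sigma_1(\tau)\dd\tau.
\]
In case (b), we have $c=\frac{3m+1}{m+1}$ and $c+\frac1{m-1}=\frac{m}{m-1}\Lambda(1)$.
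So in both cases $Z$ is given by \eqref{eq:Z}, and is positive.

Define $\Theta\coloneqq\Theta_1+\Theta_2$, where $\Theta_1\coloneqq(\e^{c\tau}d)^{\mu'}=\e^{-\mu'\xi}$ and $\Theta_2\coloneqq\e^{2\tau}|x'|^2$.
By \eqref{eq:powers} and \eqref{eq:dispersion},
\[
\cL\Theta_1\ge(m-1)\mu'[c-\mathsf c(\mu')]\Theta_1,
\]
and $c>\mathsf c(\mu')$ because $\mu<\mu'<\kappa$.
In case (b), Young's inequality also gives $\cL\Theta_2\ge\frac{m-1}2\Theta_2-O(\e^{2\tau}d^2)$.
There $\mu'<2<\mu'c$, so $\e^{2\tau}d^2\le r_0^{2-\mu'}\Theta_1$.
After shrinking $r_0$, we thus have $\cL\Theta\gtrsim\Theta$ in $\cO$ in both cases.

Let $v\coloneqq\phi-Ad^\mu$.
By the choice of $A$, we have $\cL(Ad^\mu)=m\sigma_1d^\mu+O(Ahd^\mu)$, and $Ahd^\mu\lesssim\Theta_1$.
Hence \eqref{eq:linear} gives
\[
|\cL v+N|\lesssim\Theta\quad\text{in }\cO.
\]
By \eqref{eq:phi0}, $|v|\lesssim\Theta$ at $\tau=0$.
On $\Omega\cap\partial B_{r_0}$, we have $\Theta\gtrsim1$, so $|v|\lesssim1+\Theta_1\lesssim\Theta$ there as well.
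Since $N\ge0$, the maximum principle yields $v\lesssim\Theta$.

It follows that $\phi\lesssim\min\{1,\Theta^{\mu/\mu'}+\Theta\}\lesssim\Theta^{3/4}$.
By Lemma~\ref{lem:pointwise}, $N\lesssim\Theta$ for $\tau\ge1$.
For $\tau\le1$, Lemma~\ref{lem:short} gives the same bound.
So $\cL v\gtrsim-\Theta$, and a second use of the maximum principle shows that
\begin{equation}\label{eq:slow}
|\phi-Ad^\mu|\lesssim\e^{-\mu'\xi}+\e^{2\tau}|x'|^2\quad\text{in }\cO.
\end{equation}
As $Ad^\mu=\e^{-\mu c\tau}A\,\e^{-\mu\xi}$, the proposition follows.
\end{proof}

\begin{remark}\label{rem:uniform}
In case (b), the initial condition $u_0=U(0,\cdot)$ satisfies the hypothesis with $b=0$ at every point of $\partial\Omega$.
The constants in \eqref{eq:slow} are then uniform over $\partial\Omega$.
Moreover, $\e^{-c\tau}A$ converges uniformly, and its limit is bounded below because the mean curvature is.
\end{remark}

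\subsection{Fast decay}
Now suppose $\mu\ge\kappa$, so we are in case (a).
Let
\[
y\coloneqq-\log x-c_*\tau,\qquad z(\tau,y)\coloneqq\e^{\kappa y}\phi,\qquad k\coloneqq\kappa\theta\in\{\tfrac12,\tfrac32\}.
\]
By \eqref{eq:dispersion}, equation \eqref{eq:linear} takes the form \eqref{eq:KPP}.
Since $c_*=1+a+2a\kappa$, we find
\begin{equation}\label{eq:heat}
\partial_\tau z=a\partial_y^2z-F\quad\text{on }(0,\infty)\times\R,\qquad F\coloneqq\tfrac1{m-1}\e^{\kappa y}N\ge0.
\end{equation}
We have $0\le z\le\e^{\kappa y}$.
By \eqref{eq:phi0}, the initial value $z_0$ decays exponentially as $|y|\to\infty$ if $\mu>\kappa$, and $z_0-A_0\mathbf 1_{y>0}$ does so if $\mu=\kappa$.
In particular, $z\le\sup z_0<\infty$ by the maximum principle.
Hence $\phi\lesssim\e^{-\kappa y_+}$, and Lemma~\ref{lem:pointwise} gives
\begin{equation}\label{eq:F}
F\lesssim\phi^{1/3}z\lesssim\e^{-\kappa y_+/3}z\quad\text{for }\tau\ge1.
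\end{equation}

The bound $z\le\e^{\kappa y}$ acts as an absorbing boundary near $y=0$.
We therefore use the Dirichlet heat kernel
\[
G(\tau,y,y')\coloneqq\frac1{\sqrt{4\pi a\tau}}\Big[\e^{-\frac{(y-y')^2}{4a\tau}}-\e^{-\frac{(y+y')^2}{4a\tau}}\Big].
\]
For $y>0$ and $y'\in\R$, it satisfies
\begin{equation}\label{eq:G}
|G|\lesssim y|y'|\tau^{-3/2},\qquad\int_0^\infty G\dd y'\lesssim y\tau^{-1/2},\qquad\int_0^\infty|G|\dd\tau\lesssim|y'|.
\end{equation}
We begin with a bound that loses a small power of $\tau$.

\begin{lemma}\label{lem:crude}
There exists $\delta>0$ such that for all $\tau\ge0$ and $y\in\R$,
\[
F+z\mathbf 1_{y<0}\lesssim(1+\tau)^{-k+1/16}\e^{-\delta|y|}.
\]
\end{lemma}
\begin{proof}
For $\tau\le1$, Lemma~\ref{lem:short} gives $F\lesssim\e^{\kappa y}\min\{1,\e^{-2\mu y}\}$.
For $1\le\tau\le2$, the claim follows from \eqref{eq:F}.
So fix $\tau_1\ge2$ and let $B\coloneqq\frac2\kappa\log\tau_1$.
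Then $z\le\tau_1^{-2}$ for $y\le-B$.
For $y>-B$, comparison on the half-line gives
\[
z(\tau_1,y)\le\tau_1^{-2}+\int_0^\infty G(\tau_1,y+B,y')z_0(y'-B)\dd y'.
\]
We apply the first bound in \eqref{eq:G} if $\mu>\kappa$ and the second if $\mu=\kappa$.
This yields
\[
z(\tau_1,y)\lesssim(1+|y|)\,\tau_1^{-k}\log^2\tau_1\quad\text{for all }y\in\R.
\]
For $y\ge0$, we conclude using \eqref{eq:F}.
For $y<0$, we use $F\lesssim z\le z^{1-\eps}\e^{\eps\kappa y}$ with $\eps=\frac1{32}$.
\end{proof}

This suffices to compute $z$ at an intermediate distance from the front.

\begin{lemma}\label{lem:match}
There exists $Z>0$ such that $z(\tau,y)\sim Zy\tau^{-k}$ as $\tau\to\infty$, uniformly for $y\in[\frac12\tau^{1/8},2\tau^{1/8}]$.
If $\mu=\kappa$, then $Z=A_0/\sqrt{\pi a}$.
\end{lemma}
\begin{proof}
Duhamel's formula for \eqref{eq:heat} gives
\begin{equation}\label{eq:Duhamel}
\begin{aligned}
z(\tau,y)-z(\tau,-y)={}&\int_\R G(\tau,y,y')z_0(y')\dd y'\\
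&-\int_0^\tau\!\!\int_\R G(\tau-\tau',y,y')F(\tau',y')\dd y'\dd\tau'.
\end{aligned}
\end{equation}
The term $z(\tau,-y)\le\e^{-\kappa y}$ is negligible.
By Lemma~\ref{lem:crude} and the last bound in \eqref{eq:G}, the times $\tau'>\tau/2$ contribute $O(\tau^{-k+1/16})=o(y\tau^{-k})$.

Suppose $\mu=\kappa$.
By the first bound in \eqref{eq:G}, the times $\tau'<\tau/2$ contribute $O(y\tau^{-15/16})$.
The first integral in \eqref{eq:Duhamel} equals
\[
A_0\operatorname{erf}\big(y/\sqrt{4a\tau}\big)+O(y\tau^{-3/2})\sim A_0y/\sqrt{\pi a\tau}.
\]
This proves the lemma in this case.

Now suppose $\mu>\kappa$.
Then $|y|F$ is integrable on $(0,\infty)\times\R$.
For fixed $(\tau',y')$, we have $y^{-1}\tau^{3/2}G(\tau-\tau',y,y')\to y'/\sqrt{4\pi a^3}$.
By dominated convergence, $y^{-1}\tau^{3/2}z(\tau,y)\to Z$, where
\begin{equation}\label{eq:moment}
\sqrt{4\pi a^3}\,Z=\int_\R yz_0\dd y-\int_0^\infty\!\!\int_\R yF\dd y\dd\tau=\lim_{\tau\to\infty}\int_\R yz(\tau,y)\dd y.
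\end{equation}

It remains to show that $Z>0$.
Let $\omega(\tau,y)\coloneqq(y-\tau^{1/4})^2/y$ for $y>\tau^{1/4}$, and let $\omega\coloneqq0$ otherwise.
This function is $C^{1,1}$, and on $\{y>\tau^{1/4}\}$,
\[
\partial_y^2\omega=2\tau^{1/2}y^{-3}\qquad\text{and}\qquad\partial_\tau\omega=-\tfrac12\tau^{-3/4}(y-\tau^{1/4})/y.
\]
Let $\tau$ be large.
For $y\le\tau^{2/5}$, we have $\partial_\tau\omega+a\partial_y^2\omega\ge0$.
For $y\ge\tau^{2/5}$, we have $\partial_\tau\omega\ge-\tau^{-23/20}\omega$.
Moreover, \eqref{eq:F} shows that $F\le\tau^{-23/20}z$ on the support of $\omega$.
Since $z$ lies below the caloric extension of $z_0$, it decays exponentially in $y$, and we may test \eqref{eq:heat} against $\omega$.
Thus $I(\tau)\coloneqq\int\omega z\dd y$ satisfies
\[
I'\ge-2\tau^{-23/20}I\quad\text{for large }\tau.
\]
Because $u$ is bounded, $\phi\to1$ as $x\to\infty$.
So $z>0$ for $\tau>1$, by \eqref{eq:F} and the strong maximum principle.
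It follows that $\liminf_{\tau\to\infty}I>0$.
Finally, $\omega\le y_+$, and the half-line $y<0$ does not contribute to the limit in \eqref{eq:moment} by Lemma~\ref{lem:crude}.
Hence $Z>0$.
\end{proof}

We now carry this information back to the front.

\begin{proof}[Proof of Proposition~\ref{prop:edge} when $\mu\ge\kappa$]
Fix $\eps\in(0,1)$, take $\tau_1$ large, and let $D\coloneqq\tau_1^{1/8}$.
Consider
\[
v(\tau,r)\coloneqq\tau_1^kz(\tau,r-\theta\log\tau_1)\quad\text{on }[\tau_1-2\sqrt{\tau_1},\tau_1]\times[0,D].
\]
Then $v=\e^{\kappa r}\phi$, and $r=\xi$ at time $\tau_1$.
By \eqref{eq:heat} and \eqref{eq:F},
\begin{equation}\label{eq:v}
-C\e^{-\kappa r/3}v^{4/3}\le\partial_\tau v-a\partial_r^2v\le0.
\end{equation}
On the sides of the rectangle, we have $0\le v(\tau,0)\le1$ and, by Lemma~\ref{lem:match}, $|v(\tau,D)-ZD|\le\eps D$.
Throughout, $0\le v\lesssim\tau_1^k$.
A discrepancy of size $O(\tau_1^k)$ in the initial data can be absorbed by a multiple of the caloric function $\e^{-a\tau/D^2}\cos(r/D)$.
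After time $\sqrt{\tau_1}=D^4$, this correction is smaller than $1$.

Comparing with $1+(Z+\eps)r$, we therefore find
\[
v\le(Z+\eps)r+2\quad\text{for }\tau\ge\tau_1-\sqrt{\tau_1}.
\]
For these times, the left side of \eqref{eq:v} is $O(\e^{-\kappa r/4})$.
So there is a constant $C_1$, independent of $\eps$ and $\tau_1$, such that we can compare from below with $(Z-\eps)r-C_1(1-\e^{-\kappa r/4})$.
This gives $v(\tau_1,r)\ge(Z-\eps)r-C_1-1$.
Altogether,
\[
|\e^{\kappa\xi}\phi-Z\xi|\le C_1+2+\eps\xi\quad\text{at time }\tau_1\text{, for }0\le\xi\le D.
\]
We conclude by letting $\tau_1\to\infty$ and then $\eps\searrow0$.
\end{proof}

\section{Limits before the waiting time}\label{sec:limits}

We next show that the leading edge determines the limit of $u_\lambda$ for $t<0$.

\subsection{Compactness}
Let $U_\infty$ and $W_\infty$ be given by \eqref{eq:UW} with $(x_n)_+$ in place of $d$ and $|t|$ in place of $1-t$.

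\begin{definition}
A pair $(\tilde u,\tilde w)$ of continuous functions on $(-\infty,0)\times\R^n$ is \emph{admissible} if
\[
\Delta\tilde w=\tilde u,\qquad\partial_t\tilde w=\tilde u^m,\qquad0\le\tilde u\le U_\infty,\qquad0\le\tilde w\le W_\infty.
\]
Its deficits are $\tilde\psi\coloneqq1-\tilde u/U_\infty$ and $\tilde\phi\coloneqq1-\tilde w/W_\infty$, defined for $x_n>0$.
\end{definition}

Note that $\tilde u$ solves \eqref{eq:main}, so $\tilde w$ is $C^2$ in $x$ by (F2).
Admissibility is preserved by translation in $x'$ and, for all $L,S>0$, by the scaling
\begin{equation}\label{eq:scaling}
(\tilde u,\tilde w)\mapsto(S/L^2)^{\frac1{m-1}}\big(\tilde u,L^{-2}\tilde w\big)(St,Lx).
\end{equation}
These maps act on the deficits by composition.
We complete \eqref{eq:blowup} to a pair by setting $w_\lambda(t,x)\coloneqq\ell^{-2}(\lambda/\ell^2)^{1/(m-1)}w(1+\lambda t,\ell x)$, where $\ell=\ell(\lambda)$.

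\begin{lemma}\label{lem:compact}
The set of admissible pairs is compact under locally uniform convergence.
Every sequence $(u_{\lambda_j},w_{\lambda_j})$ with $\lambda_j\searrow0$ has a subsequence that converges for $t<0$ to an admissible pair, and the deficits converge as well.
In case \textup{(b)}, this remains true if the blow-ups are centered at varying points of $\partial\Omega$, with $e_n$ the inner normal.
Finally, if an admissible pair has $\tilde\psi=0$ at some point, then $\tilde\phi=0$ at that point.
\end{lemma}
\begin{proof}
By convexity, $d\le(x_n)_+$, so $u_\lambda\le U_\infty$ and $w_\lambda\le W_\infty$.
Near $\partial\Omega$, we have $|\Delta w_0-u_0|\lesssim d^q$.
Hence \eqref{eq:Lapw} shows that $\Delta w_\lambda-u_\lambda=O(\lambda^{1/(m-1)})$ on compact sets.
In each of the families considered, the first components are locally equicontinuous by (F2).
So are the second components, since they are locally bounded together with their Laplacians and time derivatives.
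The deficits converge because $d(\ell x)/\ell\to(x_n)_+$.
All these bounds are uniform over $\partial\Omega$.

Now suppose $\tilde\psi(t_0,x_0)=0$.
Near a point where $\tilde u=U_\infty>0$, both are smooth positive solutions.
By the strong maximum principle, they agree in a backward neighborhood of that point.
By continuity, $\tilde\psi(\cdot,x_0)$ thus vanishes on all of $(-\infty,t_0]$.
So $(W_\infty-\tilde w)(\cdot,x_0)$ is constant there.
This constant is $0$, because $W_\infty\to0$ as $t\to-\infty$.
\end{proof}

\subsection{Behind the front}
In the region where \eqref{eq:KPP} degenerates, we only need to know that the deficit is not small.

\begin{lemma}\label{lem:behind}
For each $K\in\R$, there exist $\delta,\tau_0>0$ such that $\psi(\tau,x)\ge\delta$ whenever $\tau\ge\tau_0$, $x\in\Omega$, and $\xi(\tau,x)\le K$.
\end{lemma}
\begin{proof}
We may take $K$ large.
In case (b), we may also assume that $u_0=U(0,\cdot)$, since this only decreases $\psi$.
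So in both cases, $u$ is positive and smooth on the collar $\{0<d<2d_0\}$.
By Proposition~\ref{prop:edge} and Remark~\ref{rem:uniform}, $\phi$ has a positive lower bound on $\{\xi=K\}$ for large $\tau$.

The same is true of $\psi$.
Otherwise, take points $(\tau_j,x_j)$ with $\xi=K$, $\tau_j\to\infty$, and $\psi\to0$.
Blow up about the point of $\partial\Omega$ nearest $x_j$, with $\lambda_j=\e^{-\tau_j}$.
A limit pair has $\tilde\psi=0<\tilde\phi$ at $(-1,\e^{-K}e_n)$, contrary to Lemma~\ref{lem:compact}.

Because $u$ is bounded, we also have $\psi\ge\frac12$ on $\{d\ge d_0\}$ for large $\tau$.
Fix $\tau_0$ such that both lower bounds hold for $\tau\ge\tau_0$.
For $\beta\in(0,1]$, the function $\beta U$ is a supersolution on the collar, since
\[
\Delta(\beta U)^m=\beta^m(1-h)\partial_tU\le\partial_t(\beta U).
\]
Taking $\beta=1$, the strong maximum principle shows that $\psi(\tau_0,\cdot)>0$ on the collar.
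Thus for some $\delta>0$, we have $u\le(1-\delta)U$ on the parabolic boundary of the region $\{\tau\ge\tau_0,\ \xi\le K,\ d\le d_0\}$.
The classical comparison principle extends this bound to the whole region.
\end{proof}

\subsection{Uniqueness}
For admissible pairs, we write $\xi\coloneqq\log(|t|^c/x_n)$.

\begin{definition}
An admissible pair is a \emph{wave of amplitude} $Z>0$ if
\begin{enumerate}
\item[(W1)] $\tilde\phi/g(\xi)\to Z$ uniformly as $\xi\to\infty$, and
\item[(W2)] $\inf_{\xi\le K}\tilde\phi>0$ for each $K\in\R$.
\end{enumerate}
\end{definition}

The next proof uses concavity in the manner of Krasnosel'skii's argument for concave operators~\cite{K}.

\begin{proposition}\label{prop:unique}
There is at most one wave of each amplitude.
\end{proposition}
\begin{proof}
Take two waves of the same amplitude, with deficits $(\psi_1,\phi_1)$ and $(\psi_2,\phi_2)$.
By (W1) and (W2), $M\coloneqq\sup\phi_1/\phi_2$ is finite.
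Suppose $M>1$, and choose points at which the ratio tends to $M$.
By (W1), $\xi$ is bounded above along these points.
By (W2), $\phi_2$ is bounded below there.

We move each point to $P\coloneqq(-1,e_n)$ by a translation and a scaling \eqref{eq:scaling}, and we pass to a limit.
Keeping the same notation, we obtain two admissible pairs with $\phi_1\le M\phi_2$ everywhere and
\[
\phi_1(P)=M\phi_2(P)>0.
\]
The function $V\coloneqq W_\infty(M\phi_2-\phi_1)$ has an interior minimum at $P$.
Hence at that point,
\[
0\le\Delta V=U_\infty(M\psi_2-\psi_1)\qquad\text{and}\qquad0=\partial_tV=U_\infty^m\big[Mf(\psi_2)-f(\psi_1)\big].
\]
As $f$ is increasing, $f(\psi_1)\ge Mf(\psi_1/M)$.
Since $f$ is strictly concave and $f(0)=0$, this forces $\psi_1(P)=0$.
Then $\phi_1(P)=0$ by Lemma~\ref{lem:compact}, a contradiction.
So $\phi_1\le\phi_2$, and the reverse inequality follows by symmetry.
\end{proof}

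\begin{corollary}\label{cor:limit}
For $t<0$, the pair $(u_\lambda,w_\lambda)$ converges locally uniformly as $\lambda\searrow0$ to the wave of amplitude $Z$, with $Z$ as in Proposition~\ref{prop:edge}.
Its first component $\cU_Z$ is independent of $x'$ and satisfies \eqref{eq:selfsim} and
\begin{equation}\label{eq:amplitude}
\cU_Z(t,x_n)=L^{-\frac2{m-1}}\cU_1(t,Lx_n),\qquad L\coloneqq Z^{1/\min\{\mu,\kappa\}}.
\end{equation}
The function $\cU_1$ depends only on $m$ and $c$.
\end{corollary}
\begin{proof}
Take a subsequential limit from Lemma~\ref{lem:compact}, and fix $(t,x)$ with $t<0<x_n$.
At the corresponding point $(1+\lambda t,\ell(\lambda)x)$, the original variable $\xi$ tends to $\log(|t|^c/x_n)$.
Also, the quantity $\e^\tau|x'|$ there is $O(\ell(\lambda)/\lambda)$, which tends to $0$ because $c>1$.
So Proposition~\ref{prop:edge} yields (W1).
By Lemma~\ref{lem:behind} and \eqref{eq:average}, the limit also satisfies (W2).
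Proposition~\ref{prop:unique} now implies convergence of the whole family.

Translations in $x'$ and the scalings \eqref{eq:scaling} with $L=S^c$ preserve $\xi$, so they fix the wave.
The scaling with $S=1$ replaces $\xi$ by $\xi-\log L$, so it multiplies the amplitude by $L^{\min\{\mu,\kappa\}}$.
This gives \eqref{eq:selfsim} and \eqref{eq:amplitude}.
Finally, a wave that is independent of $x'$ is a wave in dimension one, and $c$ and $m$ determine $g$.
\end{proof}

\section{The onset of motion}\label{sec:onset}

It remains to continue the convergence through $t=0$, where the barrier $U_\infty$ blows up.
The deficit behind the front provides a barrier that lasts longer.

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
By Lemma~\ref{lem:behind} with $K=0$, there is $\gamma\in(0,1]$ such that for small $\lambda$,
\[
p(1-\lambda,\cdot)\le\frac{d^2}{2(m+1)(1+2\gamma)\lambda}\quad\text{on }\{d\ge\ell(\lambda)\}.
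\]
On $\{d\le\ell(\lambda)\}$, we use $u\le U$ and $d^2\le\frac14[d+\ell(\lambda)]^2$.
Since $d\le(x_n)_+$, the inequality
\begin{equation}\label{eq:later}
p(t,x)\le\frac{[x_n+\ell(\lambda)]_+^2}{2(m+1)(1+2\gamma\lambda-t)}
\end{equation}
thus holds on $\R^n$ at $t=1-\lambda$.
The right side is a translate of \eqref{eq:parabola}.
By (F1), \eqref{eq:later} persists for $1-\lambda\le t\le1+\gamma\lambda$.

Given $S\ge1$, we apply this with $S\lambda/\gamma$ in place of $\lambda$.
The ratio $\ell(S\lambda/\gamma)/\ell(\lambda)$ stays bounded as $\lambda\searrow0$.
So there is a constant $C_S$ such that for small $\lambda$, the pressure of $u_\lambda$ satisfies
\begin{equation}\label{eq:bound}
p_\lambda(t,x)\le C_S(x_n+C_S)_+^2\quad\text{for }|t|\le S.
\end{equation}
By (F2), every sequence $u_{\lambda_j}$ with $\lambda_j\searrow0$ therefore has a subsequence that converges locally uniformly on $\R\times\R^n$.
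The limit is a solution, and it equals $\cU_Z$ for $t<0$ by Corollary~\ref{cor:limit}.
By (F1), there is only one such solution.
We continue to call it $\cU_Z$.
For the same reason, it is independent of $x'$ and satisfies \eqref{eq:selfsim} and \eqref{eq:amplitude} for all $t\in\R$.
It is nonzero by (W1).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:line} and~\ref{thm:convex}]
Let $\eta_Z\coloneqq\sup\{r\in\R:\cU_Z(1,-r)>0\}$, which is less than $\infty$ by \eqref{eq:bound}.
By \eqref{eq:selfsim}, the leftmost point of the support of $\cU_Z(t,\cdot)$ is $-\eta_Zt^c$ for $t>0$.
Hence (F3) implies that $\eta_Z>0$.
We claim that
\begin{equation}\label{eq:zeta}
\zeta(1+\lambda)/\ell(\lambda)\to\eta_Z\quad\text{as }\lambda\searrow0.
\end{equation}
The lower bound follows at once from Theorem~\ref{thm:profile}.

For the upper bound, fix $\eps>0$ and take $x_1=-re_n$ with $r\ge\eta_Z+\eps$.
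We show that $u_\lambda(1,x_1)=0$ for small $\lambda$, uniformly in $r$.
By \eqref{eq:bound}, we can assume that $r$ lies in a bounded interval.
On the cylinder $[-1,1]\times\overline{B_\eps(x_1)}$, we have $\cU_Z=0$, so $u_\lambda\to0$ uniformly.
Moreover, $u_\lambda$ vanishes on the bottom of this cylinder.
So for small $\lambda$, the pressure $p_\lambda$ lies below
\[
\frac{|x-x_1|^2}{[2n(m-1)+4](2-t)}
\]
on the parabolic boundary.
This function is the pressure of a solution of \eqref{eq:main}.
By (F1), $u_\lambda(1,x_1)=0$, and \eqref{eq:zeta} follows.

Finally, \eqref{eq:amplitude} gives $\eta_Z=\eta_1Z^{-1/\min\{\mu,\kappa\}}$, where $\eta_1$ depends only on $m$ and $c$.
Inserting the values of $Z$ from Proposition~\ref{prop:edge}, we obtain both theorems.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:universal}]
We can assume that $u_0\not\equiv0$.
The dilation $p\mapsto L^{-2}p(t,Lx)$ preserves \eqref{eq:main} and \eqref{eq:below}, so we can also assume that $\sup p_0=1$.
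Let $\bar u$ be the one-dimensional solution with initial pressure $\min\{1,x_+^2/(2(m+1))\}$.
This satisfies Hypothesis Q$(\mu)$ with $b=0$ for any $\mu>\kappa$, and it depends only on $m$.
Given $x\notin\overline\Omega$, choose coordinates in which the nearest point of $\overline\Omega$ is $0$ and $x=-re_n$.
Then $\Omega\subset\{x_n>0\}$, so (F1) gives $u(t,x)\le\bar u(t,-r)$.
The corollary follows from Theorem~\ref{thm:line} applied to $\bar u$.
\end{proof}

\end{document}
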